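\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{The rational finite type invariants\\ of closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
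\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to determine all rational valued finite type invariants, in the sense of Cochran and Melvin \cite{CM}, of closed oriented $3$-manifolds. Their finiteness theorem \cite[Theorem 2.1]{CM} says that the graded pieces of their filtration are finitely generated. We compute these groups up to torsion, for every closed manifold and in every degree, by constructing a universal invariant.

For homology spheres the theory is Ohtsuki's \cite{O1}, and the answer is known. Trivalent graphs give an upper bound \cite{GO}, and Le \cite{Le} showed that the invariant of Le, Murakami and Ohtsuki \cite{LMO} attains it. When the first betti number $b_1$ is positive, that invariant sees very little. It reduces to the Alexander polynomial if $H_1=\Z$ \cite{GH}, and it is trivial if $b_1>3$ (see \cite[\S1]{CM}). Cochran and Melvin gave an upper bound by Feynman diagrams and showed that it is not sharp for $S^1\times S^2$. They proved that the graded group has infinite rank if $b_1=1$, and also if the manifold is ``robust'', a condition on quantum invariants which forces $3\mid b_1$.

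In the parallel theory of Goussarov and Habiro, upper bounds for closed manifolds were announced by Habiro \cite[\S8]{Ha} and proved by Garoufalidis \cite{Ga}. The latter found a ``brane relation'' arising from closed surfaces, and left open the question of lower bounds. Particular invariants come from Reidemeister torsion \cite{Ma2}, and for $b_1=1$ there is also the two-loop invariant of Lescop \cite{Les}. As far as we know, neither theory has been computed for any closed manifold with $b_1>0$.

We first describe the idea informally. The \AA rhus integral \cite{BGRT} treats the Kontsevich integral of a surgery link as a Gaussian integrand, with one variable for each component. If the linking matrix is singular, the variables in its kernel cannot be integrated. We leave them in place and record the integrand up to changes of these variables, that is, modulo divergences. (Cattaneo and Mn\"ev \cite{CaM} handle the zero modes of perturbative Chern--Simons theory in the same spirit.) The cubic term of the integrand is the triple cup product form. It is unchanged by the surgeries of \cite{CM}, so it should be factored out, and it then twists the divergence.

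Now for the definitions. All $3$-manifolds are connected and oriented, and $M$ is closed.

\begin{definition}
A framed link $K$ in a manifold $N$ is \emph{admissible} if its components are null-homologous, have pairwise linking numbers zero, and have framings $\pm1$. Put $[N,K]=\sum_{S\subset K}(-1)^{|S|}N_S$, where $N_S$ is the result of surgery on the sublink $S$. Let $\cM(M)$ be the rational vector space with basis the manifolds $N$ obtained from $M$ by admissible surgeries. Let $\cM_\ell(M)$ be spanned by the $[N,K]$ in which $K$ has $\ell$ components, and set $\cG_\ell(M)=\cM_\ell(M)/\cM_{\ell+1}(M)$. The invariants of degree at most $\ell$ form the dual $\cO_\ell(M)$ of $\cM(M)/\cM_{\ell+1}(M)$, and $\cO(M)=\bigcup_\ell\cO_\ell(M)$.
\end{definition}

Thus $\cM_\ell$ and $\cG_\ell$ are the groups of \cite{CM} tensored with $\Q$. Write
$$A=H_1(M;\Z),\qquad H=A\otimes\Q,$$
and let $\mu\in\Lambda^3H$ be the triple cup product form on $H^*=H^1(M;\Q)$. Let $\Gamma$ be the group of automorphisms of $A$ which fix the image of $[M]$ in $H_3(A)$. A \emph{marking} of $N$ is an isomorphism $H_1(N)\to A$. Admissible surgery transports markings, and starting from $(M,\id)$ one obtains marked versions $\cM^*_\ell(M)$ and $\cG^*_\ell(M)$ of the spaces above.

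A \emph{diagram} colored by a vector space $V$ is a finite graph with vertices of valence one (\emph{legs}) and three. Each trivalent vertex has a cyclic orientation, each leg is colored by a vector, and each component has a trivalent vertex. Diagrams are taken modulo multilinearity and the AS and IHX relations. An edge is \emph{internal} if both its ends are trivalent, and the \emph{degree} of a diagram is its number of internal edges. The connected diagrams of degree zero are the \emph{Y's}, and we identify their span with $\Lambda^3V$.

In a \emph{rooted} diagram $u$ one leg, the root, is colored instead by a covector $\xi$. To glue the root to a leg colored $a$ is to fuse the two into an edge and multiply by $\xi(a)$. Let $\dv u$ be the sum of the gluings of the root to the other legs of $u$, and $u(F)$ the sum of its gluings to the legs of a diagram $F$.

\begin{definition}\label{def:B}
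Let $\cD_\ell$ be the span of the $H$-colored diagrams of degree $\ell$ with no Y component. Let $\cB_\ell(M)$ be the quotient of $\cD_\ell$ by the elements
$$\dv_\mu u=\dv u+u(\mu),$$
where $u$ is a rooted diagram of degree $\ell-1$ in which no component, except possibly that of the root, is a Y.
\end{definition}

These spaces are finite dimensional. For example, $\cB_1(M)$ is the quotient of $S^2\Lambda^2H$ by $\Lambda^4H$ and the products $(\iota_\xi\mu)\cdot\omega$, where $\iota_\xi$ denotes contraction. The relation $\dv u=0$ is Garoufalidis's brane relation, and ours is its twist by the cup product.

Sections 2 and 3 construct an invariant $Z(M)\in\prod_\ell\cB_\ell(M)$, which is the \AA rhus integral when $b_1=0$. Our main result is proved in section 4.

\medskip\noindent
{\bf Theorem 4.1.} (structure theorem) {\it For every closed $M$ and every $\ell$, the invariant $Z$ induces isomorphisms
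$$\cG^*_\ell(M)\cong\cB_\ell(M),\qquad \cG_\ell(M)\cong\cB_\ell(M)_\Gamma,$$
where the subscript denotes coinvariants. Every rational finite type invariant factors through $Z$.}
\medskip

In section 5 we remove all hypotheses from the rational non-triviality theorem \cite[Corollary 4.15c]{CM}.

\medskip\noindent
{\bf Theorem 5.1.} (non-triviality) {\it For every closed $M$, the algebra $\cO(M)$ is an integral domain of infinite transcendence degree. In particular $\bigoplus_\ell\cG_\ell(M)$ is infinite dimensional.}
\medskip

Cochran and Melvin asked when every finite type invariant of a homology sphere $\Sigma$ can be read off from a finite type invariant of $M\#\Sigma$, and they gave positive evidence modulo primes \cite[Corollary 4.16]{CM}. Section 6 shows that over $\Q$ this can fail completely.

\medskip\noindent
{\bf Theorem 6.1.} (invisible summands) {\it If $M$ contains a non-separating $2$-sphere and $\Sigma$ is an integral homology sphere, then no rational finite type invariant distinguishes $M\#\Sigma$ from $M$.}
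\medskip

In section 7 we show that Garoufalidis's upper bound in the Goussarov--Habiro theory is sharp for marked closed manifolds. Two things allowed by the finiteness theorem are not addressed here: the torsion of the integral groups, and manifolds with boundary.

\section{Divergences}

This section contains three formal lemmas. The calculus is that of \cite[II]{BGRT}. As in Garoufalidis and Kricker \cite{GK}, we work with group-like series throughout. This is what allows the cubic term to be factored out.

A \emph{series} is an infinite sum of diagrams with finitely many terms for each number of trivalent vertices. The product is disjoint union. A series is \emph{group-like} if it is $e^W$ with $W$ a series of connected diagrams. Its \emph{Y-part} is the term of $W$ in $\Lambda^3V$. Note that
\begin{equation}\label{eq:leib}
\dv(u\,e^W)=(\dv u+u(W))\,e^W.
\end{equation}

Let $Q:V^*\to V$ be symmetric. We also regard $Q$ as a sum of \emph{struts}, that is, edges with two colored ends. Put $\dv_Qu=\dv u+u(Q)$, where $u(Q)$ is $u$ with its root $\xi$ replaced by an ordinary leg colored $Q\xi$. Then $\dv(u\,e^{Q/2})=(\dv_Qu)\,e^{Q/2}$.

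\begin{definition}
A \emph{$Q$-flow} is a family $F_s$ of group-like series such that
$$\tfrac{d}{ds}F_s=\dv_Q(u_sF_s)$$
for some series $u_s$ of connected rooted diagrams. All coefficients are required to be polynomial in $s$. Two series are \emph{$Q$-equivalent} if they are joined by a finite chain of $Q$-flows.
\end{definition}

\begin{lemma}\label{lem:flow} {\rm (flow lemma)}
If $F_0$ and $F_1$ are $0$-equivalent, then they have the same Y-part $\mu$, and $e^{-\mu}(F_1-F_0)$ is a series of relations $\dv_\mu u$ of the kind in Definition \ref{def:B}.
\end{lemma}

\begin{proof}
Along a $0$-flow $F_s=e^{W_s}$ we have $\frac d{ds}W_s=\dv u_s+u_s(W_s)$. Every term on the right has an internal edge, so $\mu$ is constant. The series $e^{-\mu}F_s$ has no Y components, and by (\ref{eq:leib}) its derivative is $\dv_\mu(u_s\,e^{-\mu}F_s)$. Now integrate in $s$.
\end{proof}

Let $p:V\to V/\im Q$ be the projection. The dual of $V/\im Q$ is $\ker Q$. A \emph{propagator} is a symmetric map $g:V\to V^*$ with $QgQ=Q$. Equivalently, it is a symmetric form on $V$ which restricts to the inverse of $Q$ on $\im Q$. Let $\Delta_g$ be the sum over all ways of fusing one unordered pair of ordinary legs, colored $a$ and $b$ say, with weight $g(a,b)$. Define
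$$I_g(F)=p\,(e^{-\Delta_g}F),$$
where $p$ is applied to all the remaining colors.

\begin{lemma}\label{lem:int} {\rm (integration lemma)}
If $F$ is group-like with Y-part $\tau$, then $I_g(F)$ is group-like with Y-part $p(\tau)$. Its $0$-equivalence class depends only on the $Q$-equivalence class of $F$, and not on $g$.
\end{lemma}

\begin{proof}
The operator $e^{-\Delta_g}$ sums over all sets of disjoint pairs of legs. Sorting the result by components shows that $e^{-\Delta_g}F$ is group-like with Y-part $\tau$. It also shows that if $u$ is connected and rooted, then $e^{-\Delta_g}(uF)=\bar u\,e^{-\Delta_g}F$ with $\bar u$ a series of connected rooted diagrams.

Let $v$ have root $\xi$. The operators $e^{-\Delta_g}$ and $\dv$ commute. In $e^{-\Delta_g}(v(Q))$ the new leg $Q\xi$ is either left free, in which case $p$ kills it, or fused to a leg $a$ with weight $-(gQ\xi)(a)$. Hence
$$I_g(\dv_Qv)=\dv\bigl(p\,e^{-\Delta_g}v'\bigr),$$
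where $v'$ is $v$ with its root recolored $\xi-gQ\xi\in\ker Q$. So $I_g$ takes $Q$-flows to $0$-flows.

The difference of two propagators vanishes on $\im Q\times\im Q$. It is therefore a sum of forms $\xi\otimes\eta+\eta\otimes\xi$ with $\xi\in\ker Q$. Let $g_s$ be the segment joining the two, and write $e^{-\Delta_{g_s}}F=e^{W_s}$. The derivative of this series is $-\dv(u_se^{W_s})$. Here $u_s$ is obtained from $W_s$ by turning a leg $a$ into a root colored $\eta(a)\xi$, summed over all legs and all the pairs $(\xi,\eta)$. Applying $p$ gives a $0$-flow.
\end{proof}

For the last lemma, let $P$ be a group-like series, with struts allowed, whose legs are colored by a finite set of symbols. Suppose that for each new symbol $z$ we are given a Lie series $\lambda_z$ in the old ones. Draw $\lambda_z$ as a series of trees, each with an output leg colored $z$ and inputs labelled by old symbols. Let $\lambda_*P$ be the sum of all label-preserving ways to fuse all the inputs of $\exp(\sum_z\lambda_z)$ with all the legs of $P$. It has the form $e^{Q/2}F$ with $F$ group-like, and $Q$ depends only on $P$ and the linear terms of $\lambda$. Symbols which are not mentioned have $\lambda_z=z$.

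\begin{lemma}\label{lem:bch} {\rm (Campbell--Hausdorff lemma)}
In each of the following cases the two choices of $\lambda$ give the same $Q$ and $Q$-equivalent series $F$.
\begin{enumerate}
\item[\rm a)] $\lambda_z=\log(e^ae^b)$, or $\lambda_z=\log(e^be^a)$.
\item[\rm b)] $(\lambda_x,\lambda_y)=(x+y,\,y)$, or $(\lambda_x,\lambda_y)=(\log(e^xe^y),\,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a), take the path $\lambda_z(s)=e^{-s\ad a}\log(e^ae^b)$, whose derivative is $[\lambda_z(s),a]$. Let $\rho$ be the Y representing $[\,\cdot\,,a]$, with output colored $z$ and with its blank input made a root dual to $z$.

For b), take the straight path. The derivative of $\lambda_x(s)$ is a series of nonlinear Lie monomials, each containing $y$. Let $\rho$ be this series, with output colored $x$, and with one input $y$ of each tree made a root dual to $y$.

In both cases the linear terms are constant in $s$, and
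$$\tfrac d{ds}\exp\Bigl(\sum\lambda_z(s)\Bigr)=\dv\Bigl(\rho\,\exp\sum\lambda_z(s)\Bigr),$$
where the root is glued only to outputs. Indeed, gluing it to the outputs of the exponential gives the left side. Gluing it to the output of $\rho$ gives a loop in case a), which vanishes by AS, and gives zero in case b), where the colors differ. Now fuse the inputs with $P$ and separate off the component of the root. This yields $\frac d{ds}\lambda(s)_*P=\dv(u_s\,\lambda(s)_*P)$, where each term of $u_s$ is connected and has a trivalent vertex. That is a $Q$-flow.
\end{proof}

\section{A universal invariant}

In this section we construct $Z$ and compute its leading term on $[M,K]$.

\begin{theorem}\label{thm:Z}
Every closed $M$ has an invariant $Z(M)\in\prod_\ell\cB_\ell(M)$, represented by a group-like series. It is natural for orientation preserving diffeomorphisms and multiplicative under connected sum.
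\end{theorem}

We recall what is needed about the Kontsevich integral, formed with a rational even horizontal associator. Let $\nu$ be its value on the unknot. A \emph{based diagram} of a framed oriented link $L\subset S^3$ is a decomposition into elementary parenthesized tangles, together with a point on each component at one of the dividing levels. Multiply the integrals of the pieces without joining the skeleton at the base points. Insert one more $\nu$ on each component, and apply the inverse Poincar\'e--Birkhoff--Witt map. Color the legs on each component by its meridian in $V=H_1(S^3-L;\Q)$. The result has the form
$$e^{Q/2}F_L,$$
where $Q$ is the linking matrix and $F_L$ is group-like. This is the integral of dotted links used in \cite[II, \S3]{BGRT}. It has the following properties \cite{BGRT,LM,LMMO,O2}.

\begin{enumerate}
\item[(K1)] Deleting a component sets its color to zero, reversing a component negates its color, and split unions give products. Concatenating strands $a$ and $b$ into $z$ is the operation $\lambda_*$ with $\lambda_z=\log(e^ae^b)$. Doubling $y$ is the operation with $\lambda_y=\lambda_{y'}=y$.
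\item[(K2)] Two based diagrams of $L$ are related by moves which preserve the value, together with moves of one base point along its component. (The base points can be moved out of the way of each elementary isotopy.) The values before and after a base point move are the two concatenations of the series obtained by cutting at both points.
\item[(K3)] Slide $x$ over $y$, with their base points at the ends of the band. The new value is obtained by doubling $y$ and concatenating $x$ with the new copy.
\end{enumerate}

Property (K3) is the handle slide formula of \cite{LMMO}. It is usually stated after closing up the skeleton, but its proof moves no leg across a base point. After $y$ is doubled, the band contributes an associator with a cup and an associator with a cap. Each of these equals $\Delta(\nu^{1/2})(1\otimes\nu^{-1/2})$ on the two copies of $y$, where $\Delta$ denotes doubling. Such elements commute with doubled diagrams, and they are absorbed by the extra factors $\nu$.

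\begin{proof}[Proof of \ref{thm:Z}]
Let $M=S^3_L$, so that $V/\im Q=H$. By (K2) and Lemma \ref{lem:bch}a, the $Q$-equivalence class of $F_L$ depends only on $L$. By (K3) and Lemma \ref{lem:bch}b, a handle slide changes this class only by the recoloring $y\mapsto x+y$. That recoloring induces on $V/\im Q$ the same map as the diffeomorphism associated with the slide.

Let $\kappa_\pm=I_g(F_{U_\pm})$ for the $\pm1$-framed unknots $U_\pm$. These are group-like series of closed diagrams, equal to $1$ plus terms of degree at least $3$. Put
$$\kappa_L=\kappa_+^{-\sigma_+}\kappa_-^{-\sigma_-},$$
where $\sigma_\pm$ count the positive and negative eigenvalues of $Q$. By Lemma \ref{lem:int} and (K1), the $0$-equivalence class of $\kappa_LI_g(F_L)$ is natural under all Kirby moves. Every orientation preserving diffeomorphism is realized by Kirby moves \cite[Theorem 5.3.6]{GS}, so this class is natural under diffeomorphisms.

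Its Y-part is $\mu$. To see this, use handle slides to arrange that $L=L_0\cup L_1$, where $Q$ is the sum of zero on $L_0$ and a nonsingular matrix on $L_1$. The Y-part is then given by the triple Milnor numbers of $L_0$ \cite{HM}, which are the triple cup products of $M$ \cite{Tu}. This holds up to a universal sign, which we absorb in the convention for orienting trivalent vertices.

By the flow lemma we may now define
$$Z(M)=\kappa_L\,e^{-\mu}I_g(F_L)\in\prod_\ell\cB_\ell(M).$$
Multiplicativity follows from (K1).
\end{proof}

For a marked manifold we transport $Z$ by the marking. Let
$$H_\ell=H\oplus\Q k_1\oplus\dots\oplus\Q k_\ell,\qquad \Pi_\ell=\ker(\Lambda^3H_\ell\to\Lambda^3H).$$
For a series $F$ colored by $H_\ell$, define $\langle F\rangle_\ell$ by keeping the terms with exactly two legs of each color $k_i$ and fusing those legs in pairs. If $t\in\Pi_\ell$ then $\langle e^t\rangle_\ell\in\cD_\ell$.

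Any admissible link in $S^3_J$ can be slid over $J$ until its linking numbers with $J$ vanish. The next lemma therefore applies to every admissible link.

\begin{lemma}\label{lem:lead} {\rm (leading term)}
Let $M=S^3_J$, and let $K$ be an admissible link of $\ell$ components having zero linking numbers with $J$. Then admissible surgery on $K$ preserves $\mu$, and $Z([M,K])$ has no terms of degree less than $\ell$.

Suppose the framings of $K$ are $+1$. Identify the rational homology of $0$-surgery on $K$ with $H_\ell$, using the meridians of $J$ and the meridians $k_i$ of $K$, and let $\mu+t$ be its cup product form. Then the degree $\ell$ part of $Z([M,K])$ is $\langle e^t\rangle_\ell$.
\end{lemma}

\begin{proof}
Let $\epsilon_i$ be the framings of $K$, and use the propagator $g_J\oplus\mathrm{diag}(\epsilon_i)$. Since $p(k_i)=0$, the Y-part after integration is $\mu$ for every sublink of $K$. For $S\subset K$, let $F^S$ be the part of $F_{J\cup K}$ in which the color $k_i$ occurs exactly for $i\in S$. By (K1),
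$$Z([M,K])=\kappa_J\,e^{-\mu}\sum_{S\subset K}\ \prod_{i\in S}(-\kappa_{\epsilon_i}^{-1})\prod_{i\notin S}(1-\kappa_{\epsilon_i}^{-1})\ I_g(F^S).$$
Every leg colored $k_i$ must be fused to another of the same color. So the summand for $S$ has degree at least $|S|+3(\ell-|S|)\ge\ell$.

A term of degree exactly $\ell$ has $S=K$. It comes from a product of Y's with two legs of each color $k_i$, and involves no other fusions. If all $\epsilon_i=1$, each fusion has weight $-1$, and these terms add up to $e^{-\mu}\langle e^\tau\rangle_\ell$. Here $\tau$ is the image in $\Lambda^3H_\ell$ of the Y-part of $F_{J\cup K}$. The Y-part involves only triples of distinct components and does not depend on framings. Hence $\tau=\mu+t$ by the proof of Theorem \ref{thm:Z}.
\end{proof}

\section{Combinatorial structure}

In this section we prove the main result.

\begin{theorem}\label{thm:main} {\rm (structure theorem)}
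For every closed $M$ and every $\ell$, the invariant $Z$ induces isomorphisms
$$(\cM^*/\cM^*_{\ell+1})(M)\cong\bigoplus_{j\le\ell}\cB_j(M),\qquad(\cM/\cM_{\ell+1})(M)\cong\bigoplus_{j\le\ell}\cB_j(M)_\Gamma.$$
They restrict to isomorphisms $\cG^*_\ell(M)\cong\cB_\ell(M)$ and $\cG_\ell(M)\cong\cB_\ell(M)_\Gamma$. Thus $\cO_\ell(M)$ consists of the compositions of $Z$ with the $\Gamma$-invariant linear forms on $\bigoplus_{j\le\ell}\cB_j(M)$.
\end{theorem}

The plan is to show that $[M,K]$ is a polynomial function of the tensor $t$ of Lemma \ref{lem:lead}. This polynomial will provide an inverse to $Z$.

Fix $\ell\ge1$, and write $\equiv$ for congruence modulo $\cM^*_{\ell+1}(M)$. For compact manifolds, write $E\approx E'$ if they are related by $\pm1$ surgeries on null-homologous knots, compatibly with given identifications of their boundaries and first homology groups. We use three consequences of \cite[Lemmas 1.4, 2.2--2.4]{CM}, whose proofs respect markings.

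\begin{enumerate}
\item[(F1)] For an admissible link $K$ of $\ell$ components, the class of $[N,K]$ in $\cG^*_\ell(M)$ depends only on the framings and the $\approx$ class of the exterior of $K$.
\item[(F2)] Reversing one framing negates this class, and $\cG^*_\ell(M)$ is spanned by the $[M,K]$ with $K\subset M$ and all framings $+1$.
\item[(F3)] If $K'$ has $\ell-1$ components, $C=C_1\cup\dots\cup C_r$, and $K'\cup C$ is admissible, then $[N,K']-[N_C,K']\equiv\sum_j[N,K'\cup C_j]$.
\end{enumerate}

We also use the following facts about claspers \cite{Ha,GGP}, \cite[Appendix E]{O2}. A Y-graph is a clasper with one vertex and three leaves, and a Y-link is a disjoint union of Y-graphs. Cutting an edge of a clasper into two leaves which form a small $0$-framed Hopf link does not change the surgery. The $Y_n$-equivalence relation is generated by surgery on tree claspers with $n$ vertices.

\begin{enumerate}
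\item[(C1)] Surgery on a Y-graph replaces a handlebody by another with the same kernel in the homology of the boundary. So it preserves first homology, and the admissibility of links in its complement. In a closed manifold, with a suitable orientation convention, it adds $a\wedge b\wedge c$ to the cup product form, where $a,b,c$ are the classes of the leaves \cite{Ma1}.
\item[(C2)] Surgery on a connected clasper with a trivial leaf changes nothing. If one leaf of a Y-graph is a small meridian of a knot, then the surgery leaves the ambient manifold unchanged and multiplies the homotopy class of the knot by the commutator of the other two leaves.
\item[(C3)] If a leaf of a Y-graph $G$ is split along an arc, giving Y-graphs $G'$ and $G''$, then surgery on $G$ is $Y_2$-equivalent to surgery on disjoint copies of $G'$ and $G''$.
\item[(C4)] If $\mathsf I,\mathsf H,\mathsf X$ are tree claspers with two vertices which differ as in the IHX relation, then surgery on $\mathsf I$ is $Y_3$-equivalent to surgery on disjoint copies of $\mathsf H$ and $\mathsf X$ \cite[\S2.4]{Me}.
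\end{enumerate}

For an abelian group $B$, let $\cY(B)$ be $B^{\otimes3}$ modulo antisymmetry, so that $\cY(B)\otimes\Q=\Lambda^3(B\otimes\Q)$. A Y-link $G$ in $E$ has a class $t(G)\in\cY(H_1E)$, the sum over its components of the triples of leaves.

\begin{lemma}\label{lem:Y} {\rm (Y-link lemma)}
The $\approx$ class of $E_G$ depends only on $t(G)$.
\end{lemma}

\begin{proof}
Crossing changes of $G$, and full twists of its edges and leaves, are achieved by $\pm1$ surgeries on small unknots. By (C1) these unknots are admissible in $E_G$. So the $\approx$ class depends only on the homotopy classes of the components of $G$.

In particular a $Y_2$-move preserves the $\approx$ class: cut the middle edge and unclasp the two new leaves, which then become trivial. By (C2) and (C3) the class is therefore additive in each leaf, and a null-homotopic leaf contributes nothing. Finally, a Y-graph with leaves $(a,b,c)$ can also be read as $(b,c,a)$ or, turned over, as $(a^{-1},c^{-1},b^{-1})$. These relations present $\cY(H_1E)$.
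\end{proof}

Let $T=T_1\cup\dots\cup T_\ell$ be a $+1$-framed unlink in a ball in $M$, with meridians $k_i$. The first homology of its exterior is $A_\ell=A\oplus\Z^\ell$. Let $\cY_i\subset\cY(A_\ell)$ be generated by the triples with an entry $k_i$, and put $\cY'=\sum_i\cY_i$. Then $\cY'\otimes\Q=\Pi_\ell$. For $t\in\cY'$, choose a Y-link $G$ in the exterior of $T$ with $t(G)=t$, and set
$$\Phi(t)=[M_G,T]\in\cG^*_\ell(M).$$
Lemma \ref{lem:Y}, applied to $M$, shows that $M_G\approx M$. Applied to the exterior of $T$, together with (F1), it shows that $\Phi(t)$ is independent of $G$.

\begin{lemma}\label{lem:span} {\rm (spanning lemma)}
The values of $\Phi$ span $\cG^*_\ell(M)$.
\end{lemma}

\begin{proof}
Let $K'\cup C$ be an admissible link of $\ell$ components in $N$, where $C$ is a $+1$-framed knot. A self-crossing change of $C$ is a $\pm1$ surgery on a small circle having linking number zero with $C$. By (F1), therefore,
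\begin{equation}\label{eq:htpy}
\begin{array}{c}
\text{the class of $[N,K'\cup C]$ depends only on the free}\\
\text{homotopy class of $C$ in the exterior of $K'$.}
\end{array}
\end{equation}
This homotopy class is a product of commutators $[a_j,b_j]$. By (C2), $[N,K'\cup C]\equiv[N_G,K'\cup U]$, where $U$ is a small unknot and the components of $G$ have leaves $(\text{meridian of }U,a_j,b_j)$.

Apply this to each component of a $+1$-framed admissible link $K\subset M$ in turn, pushing each new Y-link off the handlebodies already replaced. The result is $[M,K]\equiv[M_G,T]$ with $t(G)\in\cY'$. Now use (F2).
\end{proof}

Let $\widetilde\cD_\ell$ be defined like $\cD_\ell$, but without the IHX relation.

\begin{lemma}\label{lem:poly} {\rm (polynomial lemma)}
The elements $\langle e^t\rangle_\ell$ with $t\in\cY'$ span $\widetilde\cD_\ell$, and there is a linear map $\psi:\widetilde\cD_\ell\to\cG^*_\ell(M)$ with $\Phi(t)=\psi\langle e^t\rangle_\ell$.
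\end{lemma}

\begin{proof}
Fix $i$ and an element $t_0\in\cY'$ not involving $k_i$, and put $q(\tau)=\Phi(t_0+\tau)$ for $\tau\in\cY_i$. Then $q(0)=0$, because $T_i$ is in that case a split unknot.

Given $\tau_1,\tau_2,\tau_3\in\cY_i$, represent $t_0$ by a Y-link missing the disk spanned by $T_i$. Represent each $\tau_j$ by a Y-link in which every component has a leaf of class $\pm k_i$, and which meets the disk only in a subdisk $D_j$, the three subdisks being disjoint. Let $G$ be the union, and $T'=T-T_i$. If $C_S$ is a $+1$-framed curve in the disk enclosing just the $D_j$ with $j\in S$, then
$$[M_G,T'\cup C_S]\equiv q\Bigl(\sum_{j\in S}\tau_j\Bigr).$$
Place such curves at different levels above the disk. By the lantern relation, surgery on $C_{123}\cup C_1\cup C_2\cup C_3$ has the same effect as surgery on $C_{12}\cup C_{13}\cup C_{23}$. Both links are admissible together with $T'$, so (F3) gives
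$$q(\tau_1+\tau_2+\tau_3)-\sum_{j<j'}q(\tau_j+\tau_{j'})+\sum_jq(\tau_j)=0.$$
(This is the braiding lemma of \cite{O1,CM}.) Thus $q$ is a polynomial of degree at most two.

It follows that $\Phi$ has vanishing third differences along each $\cY_i$, and so is a polynomial on $\cY'$. Its values lie in a rational vector space, so it comes from a polynomial on $\Pi_\ell$. Isotopies of $M$ which reverse or permute the $T_i$ show that $\Phi$ is invariant under sign changes and permutations of the $k_i$. Being even in $k_i$, of degree at most two and without constant term, $\Phi$ has weight exactly two in each $k_i$.

Let $\mathcal S$ be the part of the symmetric algebra $S(\Pi_\ell)$ of weight two in each $k_i$. We have shown that $\Phi(t)$ is a linear function of the component of $e^t$ in $\mathcal S$. These components span $\mathcal S$, since a polynomial vanishing on a lattice is zero. So the linear function is unique, and hence invariant under permutations of the $k_i$.

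Fusing the pairs of legs identifies $\mathcal S$ with the space of diagrams having no Y component and $\ell$ numbered internal edges, modulo AS and multilinearity. Its coinvariants under renumbering are $\widetilde\cD_\ell$.
\end{proof}

\begin{lemma}\label{lem:rel} {\rm (relation lemma)}
The map $\psi$ factors through $\cB_\ell(M)$.
\end{lemma}

\begin{proof}
Let $t'\in\cY'$ not involve $k_\ell$. Represent it by a Y-link $G'$, and put $N=M_{G'}$ and $T'=T-T_\ell$. For $\omega,\omega'\in\Lambda^2A_{\ell-1}$ set
$$\beta(\omega,\omega')=\bigl\langle(k_\ell\wedge\omega)(k_\ell\wedge\omega')\,e^{t'}\bigr\rangle_\ell.$$
This is symmetric and bilinear, and
\begin{equation}\label{eq:quad}
\Phi(t'+k_\ell\wedge\omega)=\tfrac12\,\psi\beta(\omega,\omega).
\end{equation}
As $t'$ varies, the weight components of $e^{t'}$ span the corresponding weight spaces of $S(\Pi_{\ell-1})$. Hence the IHX relations are spanned by the elements
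\begin{equation}\label{eq:ihx}
\beta(a\wedge b,c\wedge d)+\beta(b\wedge c,a\wedge d)+\beta(c\wedge a,b\wedge d),
\end{equation}
with $a,b,c,d\in A_{\ell-1}$.

Likewise, the rooted diagrams of Definition \ref{def:B} are spanned by the elements $u=\langle Y(\xi,a,b)\,e^{t'}\rangle_{\ell-1}$. Here the root $\xi\in\mathrm{Hom}(A,\Z)$ is extended by zero on the $k_i$. Gluing the root to $a$ or $b$ makes a loop, which vanishes by AS. Gluing it to $\mu$ and to the factors of $e^{t'}$ gives
\begin{equation}\label{eq:brane}
\dv_\mu u=\beta\bigl(\iota_\xi(\mu+t'),\,a\wedge b\bigr).
\end{equation}
We must show that $\psi$ kills (\ref{eq:ihx}) and (\ref{eq:brane}).

\smallskip
{\sl The IHX relation.} Let $\mathsf H$ be a tree clasper in the exterior of $T'$, with leaves $a,b$ at one of its two vertices and $c,d$ at the other. Cut the middle edge and unclasp the two new leaves. This gives two Y-graphs with trivial leaves, on which surgery does nothing. The clasp is restored by $+1$ surgery on an unknot encircling both new leaves, and the framings are restored by $-1$ surgeries on a meridian of each. These three curves are admissible together with $T'$. By (F2), (F3) and (\ref{eq:quad}),
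$$[N,T']-[N_{\mathsf H},T']\equiv\pm\,\psi\beta(a\wedge b,c\wedge d).$$
By (F1), the contributions of disjoint such claspers add.

Now treat both internal edges of a tree with three vertices in this way. This gives two admissible triples of curves. Surgery on either triple alone does nothing, by (C2), so by (F3) the effect of surgery on both is $\equiv0$. Thus a $Y_3$-move in the exterior of $T'$ does not change $[N,T']$ modulo $\cM^*_{\ell+1}(M)$.

It follows from (C4) that $\psi$ kills the sum of the three terms of (\ref{eq:ihx}), taken with some signs which are independent of $a,b,c,d$. Adding over the cyclic permutations of $a,b,c$ gives an odd multiple of (\ref{eq:ihx}), whatever these signs are.

\smallskip
{\sl The divergence relation.} Let $N_0$ be the result of $0$-surgery on $T'$ in $N$. By (C1) its cup product form is $\mu+t'$. Choose a closed connected surface in $N_0$ dual to $\xi$. Since $\xi(k_i)=0$, it can be tubed off the surgery tori, and so taken in the exterior of $T'$. Standard generators $a_j,b_j$ of its fundamental group satisfy
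$$\prod_j[a_j,b_j]=1,\qquad \omega_0:=\sum_ja_j\wedge b_j=\pm\,\iota_\xi(\mu+t')\ \text{ in }\Lambda^2H_{\ell-1}.$$
By (C2), adding Y-graphs with leaves $(k_\ell,a_j,b_j)$ does not alter the homotopy class of the last component of the admissible link. By (\ref{eq:htpy}), therefore,
$$\Phi\bigl(t'+k_\ell\wedge(\omega+\omega_0)\bigr)=\Phi(t'+k_\ell\wedge\omega)$$
for all $\omega$. Comparing the terms linear in $\omega$ in (\ref{eq:quad}) gives $\psi\beta(\omega_0,\omega)=0$.
\end{proof}

\begin{proof}[Proof of \ref{thm:main}]
The case $\ell=0$ is trivial. For $\ell\ge1$ we have a map $\psi:\cB_\ell(M)\to\cG^*_\ell(M)$, which is onto by Lemma \ref{lem:span}. By Lemma \ref{lem:lead}, $Z$ induces a map $Z_\ell$ in the opposite direction.

Write $M=S^3_J$ with $T$ split from $J$. Represent $t\in\cY'$ by a Y-link $G$ in $S^3-(J\cup T)$, each of whose components has a leaf which is a small meridian of $T$. By (C2), $(M_G,T)=(M,K)$ for a link $K$ having zero linking numbers with $J$. By (C1), $0$-surgery on $K$ has cup product form $\mu+t$. So Lemma \ref{lem:lead} gives
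$$Z_\ell\,\psi\langle e^t\rangle_\ell=\langle e^t\rangle_\ell.$$
These elements span, so $Z_\ell\psi=\id$ and both maps are isomorphisms. The marked statement follows by induction on $\ell$.

It remains to forget the markings. We claim that $(M,\gamma)\approx(M,\id)$ if and only if $\gamma\in\Gamma$. This is the marked form of the theorem of Cochran, Gerges and Orr \cite{CGO}, and we recall the argument. The trace of an admissible surgery is a bordism over $K(A,1)$, which proves one implication. Conversely, if $\gamma\in\Gamma$ then the two marked manifolds are bordant over $K(A,1)$, since oriented bordism agrees with homology in dimension three. As $\pi_1M\to A$ is onto, the $1$- and $3$-handles of the bordism can be traded for $2$-handles. The attaching link then has null-homologous components and a unimodular linking matrix. It becomes admissible after blow-ups and handle slides.

Thus $\Gamma$ acts on the basis of $\cM^*(M)$, and its orbits are the unmarked manifolds. Moreover $\cM_\ell(M)$ is the image of $\cM^*_\ell(M)$. Hence $(\cM/\cM_{\ell+1})(M)$ is the space of coinvariants of $(\cM^*/\cM^*_{\ell+1})(M)$. Since $Z$ is equivariant and $\Gamma$ preserves the grading of $\bigoplus_j\cB_j(M)$, the theorem follows.
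\end{proof}

The algebra structure can be read off as well. Let $\cC$ be the space of series of connected $H$-colored diagrams other than Y's. A \emph{polynomial} on $\cC$ is understood to involve only finitely many coordinates.

\begin{corollary}\label{cor:alg}
The algebra $\cO(M)$ is isomorphic to the algebra of polynomials on $\cC$ which are invariant under $\Gamma$ and are annihilated by the vector fields $W\mapsto\dv_\mu u+u(W)$, for all connected rooted diagrams $u$.
\end{corollary}

\begin{proof}
The space $\bigoplus_j\cD_j$ is the symmetric algebra on the connected diagrams other than Y's. So $\phi\mapsto\bigl(W\mapsto\phi(e^W)\bigr)$ identifies its linear forms of finite degree with the polynomials on $\cC$. The relations are spanned by the homogeneous parts of
$$\dv_\mu(u\,e^W)=(\dv_\mu u+u(W))\,e^W$$
with $u$ connected. Hence $\phi$ kills the relations exactly when the vector fields annihilate its polynomial. Products correspond because each $Z(N)$ has a representative $e^W$.
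\end{proof}

\section{Non-triviality}

In this section we show that the theory is rationally non-trivial in every class.

\begin{theorem}\label{thm:non} {\rm (non-triviality)}
For every closed $M$, the algebra $\cO(M)$ is an integral domain of infinite transcendence degree. Hence $\dim\cO_\ell(M)$ grows faster than any polynomial in $\ell$, and $\bigoplus_\ell\cG_\ell(M)$ is infinite dimensional.
\end{theorem}

The proof uses the weight system of $\mathfrak{gl}(1|1)$, which underlies the Alexander polynomial \cite{FKV}. The marked invariants $d_m$ below are modelled on the Taylor coefficients of that polynomial (compare \cite{Ma2}), though we shall not need to identify them.

\begin{proof}
By Corollary \ref{cor:alg}, $\cO(M)$ is a subring of a polynomial ring, and so is a domain. Put $r=b_1(M)$. If $r=0$ it is the whole polynomial ring on $\cC$, which is infinite dimensional by the $\mathfrak{sl}_2$ weight system. If $r=1$, the Conway coefficients are algebraically independent \cite[Corollary 3.11]{CM}. Assume $r\ge2$.

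Let $\mathfrak g=\mathfrak{gl}(1|1)$, with even basis vectors $h,z$ and odd ones $e_\pm$. Here $[h,e_\pm]=\pm e_\pm$, $[e_+,e_-]=z$, and $z$ is central. The invariant form pairs $h$ with $z$ and $e_+$ with $e_-$. Write a point of the superspace $H^*\otimes\mathfrak g$ as
$$xh+yz+\theta e_++\bar\theta e_-.$$
The weight system turns a diagram into an invariant function. It turns a rooted diagram into an equivariant vector field with values in $H^*\otimes[\mathfrak g,\mathfrak g]$, and $\dv$ into the divergence.

The only nonzero structure constant is that of $(h,e_+,e_-)$, and an internal edge pairs $h$ with $z$. So a diagram with $n$ trivalent vertices gives a function which is homogeneous of degree $n$ in $x$. Neither the functions nor the vector fields depend on $y$, and the vector fields have no $x$-component. By invariance under $e_\pm$, the functions and the odd components of the vector fields are unchanged when $\theta$ or $\bar\theta$ is translated by an odd multiple of $x$.

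For $x\ne0$, complete $x$ to a basis of $H^*$ of determinant $\pm1$ relative to the lattice $\mathrm{Hom}(A,\Z)$. In the resulting coordinates our functions and odd components do not involve $\theta_1$ or $\bar\theta_1$. Let $(\int F)(x)$ be the coefficient of $\theta_2\bar\theta_2\cdots\theta_r\bar\theta_r$ in the function given by $F$. This Berezin integral is independent of the basis and equivariant under $\mathrm{Aut}(A)$, and it kills divergences. For each diagram $F$ and each lattice coordinate $x_i$, the product $x_i^2\int F$ is a polynomial in $x$. Since $r\ge2$, so is $\int F$. It is homogeneous of degree $n-2$.

For $W\in\cC$, let $d_m(W)\in S^{2m}H$ be the part of degree $2m$ of $\int e^{\mu+W}$. Its coordinates are polynomials in $W$. By (\ref{eq:leib}) they are annihilated by the vector fields of Corollary \ref{cor:alg}. An element $f\in S^{2m}H$ defines a symmetric bilinear form on $S^mH^*$. Let $\mathrm{Cat}(f)$ be its determinant, which is invariant under $GL_r(\Z)$. Then
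$$\phi_k=\mathrm{Cat}\circ d_{r-2+k}\in\cO(M)\qquad(k\ge1).$$
We show that these invariants are algebraically independent.

Choose a lattice basis $a_1,\dots,a_r$ of $H$, and let $q=\sum x_i^2$. Let $R$ be the sum over $i,j$ of the two-vertex trees with legs $a_i,a_j$ at each vertex. Up to a nonzero constant, $R$ gives the function
$$\sum_{i,j}(x_i\theta_j-x_j\theta_i)(x_i\bar\theta_j-x_j\bar\theta_i).$$
The Y's in $\mu$ also give a function bilinear in $\theta$ and $\bar\theta$. So $\int e^{\mu+sR}$ is a polynomial of degree $r-1$ in $s$. Its leading coefficient is a nonzero multiple of $q^{r-2}$, as one sees by taking $x$ on the first axis and using orthogonal invariance.

A wheel with $2j$ legs, all colored $a$, gives the function $\pm2a(x)^{2j}$. Hence some combination $\omega_j$ of wheels gives $q^j$. For $W=sR+\sum_js_j\omega_j$, the leading term in $s$ of $d_{r-2+k}(W)$ is a nonzero multiple of
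$$s^{r-1}h_k\,q^{r-2+k},\qquad\text{where}\quad\sum_kh_kv^k=\exp\sum_js_jv^j.$$
Now $\mathrm{Cat}(q^m)\ne0$. Indeed $q^m$ is a positive multiple of the average of $a^{2m}$ over the unit sphere, so its bilinear form is positive definite. Thus the leading term in $s$ of $\phi_k(W)$ is a nonzero multiple of a positive power of $s^{r-1}h_k$. The $h_k$ are algebraically independent, since $h_k-s_k$ involves only $s_1,\dots,s_{k-1}$. So these leading terms are algebraically independent, and therefore so are the $\phi_k$.
\end{proof}

\section{Homology sphere summands}

In this section we prove the following.

\begin{theorem}\label{thm:sum} {\rm (invisible summands)}
If $M$ contains a non-separating $2$-sphere and $\Sigma$ is an integral homology sphere, then $Z(M\#\Sigma)=Z(M)$. Hence no rational finite type invariant distinguishes $M\#\Sigma$ from $M$.
\end{theorem}

So for such $M$ the map $i^*:\cO(M)\to\cO(S^3)$ of \cite[\S4]{CM}, given by $i^*\phi(\Sigma)=\phi(M\#\Sigma)$, has only the constants in its image.

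The contrast with torsion valued invariants is sharp. Let $M=S^1\times S^2$ and let $\Sigma$ be the Poincar\'e sphere. In the integral theory, $M-M\#\Sigma$ has infinite order modulo $\bigcap_\ell\cM_\ell$, by \cite[Theorems 4.13 and 4.14]{CM}. By Theorem \ref{thm:sum} it has finite order modulo each $\cM_\ell$. Lescop's invariant \cite{Les} also separates these two manifolds, so it is not determined by rational finite type invariants in the present sense. Eisermann \cite{Ei} found a similar failure of rational invariants for knots in $S^1\times S^2$.

For the proof we use diagrams with a single color $x$, and roots dual to $x$. We write them in Lie algebra notation: $X=\ad x$, an edge is a repeated symbol $e$, and the root is $*$. Thus the wheels are $w_n=\tr X^n$. For an odd power series $f$, put
$$u_f=\tr\bigl(f(X)\ad *\bigr).$$
Let $\Theta[a^ib^jc^k]$ be the theta graph with $i$, $j$ and $k$ legs on its three edges, oriented so that
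$$\Theta[a^ib^j]=\tr\bigl(X^i\,\ad e\,(-X)^j\,\ad e\bigr).$$
By IHX we may put $a+b+c=0$, and $\Theta[\,\cdot\,]$ is invariant under permutations of $a,b,c$. Write $\Theta=\Theta[1]$. Finally let
$$\Omega^2=\exp\tr\varphi(X),\qquad \varphi(b)=\log\frac{\sinh(b/2)}{b/2}.$$

\begin{lemma}\label{lem:theta}
If $f(a)=(\sinh a-a)/\sinh^2(a/2)$, then $\dv(u_f\,\Omega^2)=\frac23\,\Theta\,\Omega^2$.
\end{lemma}

\begin{proof}
For odd $n$, gluing the root of $u_{a^n}$ to each of its legs gives $\Theta\bigl[\sum_{i+j=n-1}a^i(-b)^j\bigr]$. Hence
\begin{equation}\label{eq:divu}
\dv u_f=\Theta\Bigl[\frac{f(a)+f(b)}{a+b}\Bigr].
\end{equation}
Next, for odd $h$, the IHX relation on the middle edge gives
\begin{equation}\label{eq:bell}
\tr(f(X)\ad e)\,\tr(h(X)\ad e)=2\tr\bigl(f(X)\,\ad(h(X)e)\,\ad e\bigr)=-2\,\Theta[f(a)h(b)].
\end{equation}
For the last step, $\ad(Xe)=[X,\ad e]$ shows that $h$ is evaluated at $a+b=-c$. With $h=\varphi'$ the left side of (\ref{eq:bell}) is $u_f(\log\Omega^2)$, and $\varphi'(b)=\frac12\coth\frac b2-\frac1b$.

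Now average over the permutations of $a,b,c$. The function in (\ref{eq:divu}) has the same average as $-2f(a)/b$. So $\dv u_f+u_f(\log\Omega^2)$ is $\Theta[\,\cdot\,]$ applied to the average of $-f(a)\coth\frac b2$. This average is
$$-\frac16\sum_{\rm cyclic}f(a)\Bigl(\coth\frac b2+\coth\frac c2\Bigr)=\frac{\sum_{\rm cyclic}(\sinh a-a)}{6\sinh\frac a2\sinh\frac b2\sinh\frac c2}=\frac23,$$
because $a+b+c=0$ implies $\sinh a+\sinh b+\sinh c=4\sinh\frac a2\sinh\frac b2\sinh\frac c2$.
\end{proof}

\begin{proof}[Proof of \ref{thm:sum}]
Write $M=N\#(S^1\times S^2)$, and present the second summand by the $0$-framed unknot, with meridian $x$. Its value is $\nu^2$. We use three results of \cite{BLT}. First, $\nu$ corresponds to $\Omega$ under the Poincar\'e--Birkhoff--Witt map $\chi$. Second, $\chi\partial_\Omega$ is an algebra isomorphism, where $\partial_\Omega$ fuses all the legs of $\Omega$ to legs of its argument. Third, $\partial_\Omega\Omega$ is $\Omega$ times an invertible series of closed diagrams. Together they show that $\chi^{-1}(\nu^2)$ is $\partial_\Omega(\Omega^2)$ times a series of closed diagrams.

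Moreover $\partial_\Omega(\Omega^2)-\Omega^2$ is a divergence: in each term, fuse all but one of the legs of the operator and make the last one a root. Since the covector dual to $x$ vanishes on $H_1(N)$, it follows that $Z(M)$ is represented by $F\,\Omega^2$, where $F$ is a series colored by $H_1(N;\Q)$ with no Y components.

Let $C$ be a connected closed diagram. Delete one vertex and antisymmetrize the three resulting legs. This gives an element $\lambda$ of Vogel's algebra. Inserting $\lambda$ at a trivalent vertex is a well defined operation on connected diagrams, independent of the vertex chosen \cite{Vo}, and $\lambda\Theta=\pm C$. Apply $\lambda$ to the identity $\dv u_f+u_f(\log\Omega^2)=\frac23\Theta$, using a vertex of $u_f$. We get
$$\dv_\mu\bigl((\lambda u_f)\,F'\,\Omega^2\bigr)=\pm\tfrac23\,C\,F'\,\Omega^2$$
for every series $F'$ colored by $H_1(N;\Q)$.

Every term of $Z(\Sigma)-1$ has a factor such as $C$. Therefore $Z(M\#\Sigma)-Z(M)=(Z(\Sigma)-1)\,Z(M)=0$. The last statement follows from Theorem \ref{thm:main}.
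\end{proof}

\begin{example}
With one color, the connected diagrams of degree at most $5$ are spanned by $w_2$, $\Theta$, $w_4$ and $\Theta[a^2]$, of degrees $2,3,4,5$. By (\ref{eq:divu}) and (\ref{eq:bell}),
$$\dv u_a=\Theta,\qquad\dv u_{a^3}=\tfrac52\,\Theta[a^2],\qquad\dv(u_aw_2)=\Theta\,w_2+2\,\Theta[a^2].$$
So $\cG_3(S^1\times S^2)=\cG_5(S^1\times S^2)=0$. The first equality recovers the extra relation found in \cite[Proposition 5.21]{CM}. The second settles the undecided entry in the table of \cite[Figure 5.16]{CM}. That entry is a cyclic group whose order was known to be infinite or a multiple of $5$, and we see that it is finite.
\end{example}

\section{Relationship with the Goussarov--Habiro theory}

The same construction computes the theory based on Y-links. Let $\cF$ be the rational span of the marked manifolds obtained from $M$ by surgery on Y-links. Let $\cF_n$ be spanned by the alternating sums $[N,G]$ over the components of Y-links $G$ with $n$ components. Let $\mathcal A_n$ be the span of the $H$-colored diagrams with $n$ trivalent vertices, Y's allowed, modulo all the elements $\dv u$.

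Garoufalidis \cite[Theorem 1 and Corollary 1.4]{Ga} proved that $\mathcal A_n$ maps onto the $n$th graded quotient. He works without markings, but his proof consists of local clasper moves, which respect them. Thus $\dim\cF_n/\cF_{n+1}\le\dim\mathcal A_n$.

\begin{theorem}
For every closed $M$ and every $n$, $\cF_n/\cF_{n+1}\cong\mathcal A_n$. The series $Z^Y(N)=e^{\mu_N}Z(N)\in\prod_n\mathcal A_n$, where $\mu_N$ is the cup product form of $N$, is a universal invariant for this filtration.
\end{theorem}

\begin{proof}
By (\ref{eq:leib}), $Z^Y$ is well defined. It equals $\kappa_LI_g(F_L)$.

Each component of a Y-link $G$ in $N=S^3_J$ is presented by six framed curves \cite{GGP}. These are its three leaves, and $0$-framed Borromean rings which clasp the leaves as meridians. Replacing the Borromean rings by an unlink cancels that component and preserves the linking matrix. It amounts to deleting a braid commutator, whose integral is $1\pm Y$ plus terms with more trivalent vertices. Let $m_j^1,m_j^2,m_j^3$ be the meridians of the $j$th set of rings. If $G$ has $n$ components, then
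$$Z^Y([N,G])=\pm\,I_g\Bigl(\prod_jY(m_j^1,m_j^2,m_j^3)\Bigr)+\text{terms with more than $n$ trivalent vertices.}$$
So $Z^Y$ induces a map $\cF_n/\cF_{n+1}\to\mathcal A_n$.

Given a diagram with integral colors, build $G$ by cutting each internal edge into a small Hopf link of leaves, and realizing each leg by a leaf in its homology class. Up to sign, $p(m_j^i)$ is the class of the corresponding leaf. Each Hopf link and the two rings clasping it form a nonsingular block of the linking matrix, orthogonal to the rest. A block diagonal propagator pairs the meridians of those two rings with weight $\pm1$, and gives them no other pairing among the $m_j^i$.

Hence the image of $[M,G]$ is the given diagram, up to sign, plus diagrams with more internal edges. The map is therefore onto, and by Garoufalidis's bound it is an isomorphism.
\end{proof}

In particular Theorem \ref{thm:sum} holds for rational Goussarov--Habiro invariants as well.

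\begin{thebibliography}{LMMO}
\bibitem[BGRT]{BGRT} D. Bar-Natan, S. Garoufalidis, L. Rozansky and D. Thurston, The \AA rhus integral of rational homology 3-spheres I, II, Selecta Math. 8 (2002).
\bibitem[BLT]{BLT} D. Bar-Natan, T. Le and D. Thurston, Two applications of elementary knot theory to Lie algebras and Vassiliev invariants, Geom. Topol. 7 (2003).
\bibitem[CaM]{CaM} A. Cattaneo and P. Mn\"ev, Remarks on Chern--Simons invariants, Comm. Math. Phys. 293 (2010).
\bibitem[CGO]{CGO} T. Cochran, A. Gerges and K. Orr, Dehn surgery equivalence relations on 3-manifolds, Math. Proc. Cambridge Philos. Soc. 131 (2001).
\bibitem[CM]{CM} T. Cochran and P. Melvin, Finite type invariants of 3-manifolds, Invent. Math. 140 (2000); arXiv:math/9805026.
\bibitem[Ei]{Ei} M. Eisermann, Les invariants rationnels de type fini ne distinguent pas les n\oe uds dans $S^2\times S^1$, C. R. Acad. Sci. Paris 332 (2001).
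\bibitem[FKV]{FKV} J. Figueroa-O'Farrill, T. Kimura and A. Vaintrob, The universal Vassiliev invariant for the Lie superalgebra $\mathfrak{gl}(1|1)$, Comm. Math. Phys. 185 (1997).
\bibitem[Ga]{Ga} S. Garoufalidis, The mystery of the brane relation, J. Knot Theory Ramifications 11 (2002); arXiv:math/0006045.
\bibitem[GGP]{GGP} S. Garoufalidis, M. Goussarov and M. Polyak, Calculus of clovers and finite type invariants of 3-manifolds, Geom. Topol. 5 (2001).
\bibitem[GH]{GH} S. Garoufalidis and N. Habegger, The Alexander polynomial and finite type 3-manifold invariants, Math. Ann. 316 (2000).
\bibitem[GK]{GK} S. Garoufalidis and A. Kricker, A rational noncommutative invariant of boundary links, Geom. Topol. 8 (2004).
\bibitem[GO]{GO} S. Garoufalidis and T. Ohtsuki, On finite type 3-manifold invariants III: manifold weight systems, Topology 37 (1998).
\bibitem[GS]{GS} R. Gompf and A. Stipsicz, {\it 4-Manifolds and Kirby Calculus}, Amer. Math. Soc., 1999.
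\bibitem[HM]{HM} N. Habegger and G. Masbaum, The Kontsevich integral and Milnor's invariants, Topology 39 (2000).
\bibitem[Ha]{Ha} K. Habiro, Claspers and finite type invariants of links, Geom. Topol. 4 (2000).
\bibitem[Le]{Le} T. Le, An invariant of integral homology 3-spheres which is universal for all finite type invariants, Amer. Math. Soc. Transl. Ser. 2, 179 (1997).
\bibitem[LM]{LM} T. Le and J. Murakami, Parallel version of the universal Vassiliev--Kontsevich invariant, J. Pure Appl. Algebra 121 (1997).
\bibitem[LMMO]{LMMO} T. Le, H. Murakami, J. Murakami and T. Ohtsuki, A three-manifold invariant via the Kontsevich integral, Osaka J. Math. 36 (1999).
\bibitem[LMO]{LMO} T. Le, J. Murakami and T. Ohtsuki, On a universal perturbative invariant of 3-manifolds, Topology 37 (1998).
\bibitem[Les]{Les} C. Lescop, On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one, arXiv:1008.5026.
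\bibitem[Ma1]{Ma1} G. Massuyeau, Cohomology rings, Rochlin function, linking pairing and the Goussarov--Habiro theory of three-manifolds, Algebr. Geom. Topol. 3 (2003).
\bibitem[Ma2]{Ma2} G. Massuyeau, Some finiteness properties for the Reidemeister--Turaev torsion of three-manifolds, J. Knot Theory Ramifications 19 (2010).
\bibitem[Me]{Me} J.-B. Meilhan, On surgery along Brunnian links in 3-manifolds, Algebr. Geom. Topol. 6 (2006).
\bibitem[O1]{O1} T. Ohtsuki, Finite type invariants of integral homology 3-spheres, J. Knot Theory Ramifications 5 (1996).
\bibitem[O2]{O2} T. Ohtsuki, {\it Quantum Invariants}, World Scientific, 2002.
\bibitem[Tu]{Tu} V. Turaev, Milnor invariants and Massey products, J. Soviet Math. 12 (1979).
\bibitem[Vo]{Vo} P. Vogel, Algebraic structures on modules of diagrams, J. Pure Appl. Algebra 215 (2011).
\end{thebibliography}

\end{document}
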